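\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{\textbf{Definition}}
\newtheorem{corollary}{\textbf{Corollary}}
\newtheorem{lemma}{\textbf{Lemma}}
\newtheorem{theorem}{\textbf{Theorem}}
\newtheorem{proposition}{\textbf{Proposition}}
\newtheorem{remark}{\textbf{Remark}}

\newcommand{\mE}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Clow}{C_{\mathtt{low}}}
\newcommand{\btau}{\bar{\tau}}
\newcommand{\hW}{\hat{W}}

\begin{document}

\title{Capacity of Nondegraded Gaussian and Fading Relay Channels: When Decode-and-Forward Is Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Capacity is investigated for parallel and fading Gaussian relay channels with separate source and relay power constraints, without any degradedness assumption. Each subchannel is assigned an explicit number $\tau\in[0,1]$ that vanishes when the subchannel is physically degraded. Partial decode-and-forward is shown to achieve capacity whenever the optimal weight $\alpha^*$ in its max-min resource allocation is at least the largest $\tau$. The cases $\tau=0$ and $\alpha^*=1$ are the capacity theorems of Liang, Veeravalli and Poor. In between, the capacity can lie strictly below the cut-set bound. In particular, the capacity of the classical Gaussian relay channel with independent noises is determined whenever the source-to-relay SNR is at least $3/2$ times the sum of the other two SNRs. The threshold is shown to be the best possible for every value of $\tau$. For Rayleigh fading, $\alpha^*=1$ is shown to be necessary as well as sufficient. The necessity proof uses a scheme in which the relay decodes short blocks opportunistically. This scheme also shows that the capacity of the symmetric Gaussian relay channel with a noiseless relay link has slope one at zero link rate.
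\end{abstract}

\section{Introduction}

The relay channel was introduced in \cite{Meul71}, and its basic coding schemes and the cut-set bound were given in \cite{Cover79}. Decode-and-forward is optimal for the physically degraded Gaussian channel \cite{Cover79}, but the noises at two separate receivers are normally independent, and then the channel is not degraded. Wireless versions of the problem were studied in \cite{Host05,Kramer05}. Liang, Veeravalli and Poor \cite{LVP07} treated parallel and fading channels under separate power constraints. They solved the max-min problem for the partial decode-and-forward rate by placing a weight $\alpha$ on its multiple access term. They obtained the capacity in two situations: when every subchannel is degraded or reversely degraded, and when the optimal weight is $\alpha^*=1$. In both situations the cut-set bound is tight.

Bounds below the cut-set bound were later found for relays with a noiseless link \cite{Wu18,Wu19,Liu20} and for general relay channels \cite{Gohari22,EGN22}. The work closest to ours is that of El Gamal, Gohari and Nair \cite{EGN22}. They proved that the cut-set bound is never tight for the Gaussian relay channel with independent noises and nonzero gains. To our knowledge, the capacity of that channel has not been identified for any choice of three nonzero gains. A formula for the capacity of general relay channels was recently proposed in \cite{Ponniah26} and disproved in \cite{Shiu26}.

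In this paper, we ask when the partial decode-and-forward rate of \cite{LVP07} is the capacity. We first derive an upper bound for parallel Gaussian relay channels with arbitrary gains and noise correlations. The entropy expansion and the auxiliary variable that we use are those of \cite{EGN22}. The new step is an inequality showing that whatever the destination gains from the relay's undecoded observation is at most a fixed multiple of the relay noise that it receives. The multiple is $\tau/(1-\tau)$, where $\tau$ is the ratio of the smaller to the larger of the two source gains if the noises are independent. It follows that decode-and-forward is exactly optimal when $\alpha^*$ is at least the largest $\tau$.

We then apply this result to the classical Gaussian relay channel. Let $a$, $b$ and $c$ be the source-to-destination, source-to-relay and relay-to-destination SNRs. With independent noises, decode-and-forward achieves capacity if $b>a$ and
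\[
(b-a)^3(b-c)\ge ab^2c .
\]
This holds whenever $b\ge\frac32(a+c)$, while the scheme is suboptimal if $b<a+c$. We also show by example that the general condition cannot be weakened for any value of $\tau$.

We next study fading channels. Under Rayleigh fading the two source gains can be arbitrarily close, so that the largest $\tau$ is one. We prove that the sufficient condition of \cite{LVP07} is then also necessary, which settles when their rate is the capacity under Rayleigh fading. The proof requires a new coding scheme, whose gain comes from the fluctuations of the information density over short blocks.

The paper proceeds as follows. Section \ref{sec:par} gives the model, the upper bound and the capacity theorem. Section \ref{sec:alloc} evaluates the capacity condition and shows that it is sharp. Sections \ref{sec:full} and \ref{sec:half} treat full-duplex and half-duplex fading channels, and Section \ref{sec:concl} states what remains open. Two lemmas are proved in the appendices. Logarithms are natural, and $\cC(x):=\frac12\log(1+x)$.

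\section{Parallel Gaussian Relay Channels}\label{sec:par}

In this section, we describe parallel and fading channels by one model, in which a state selects the subchannel in use.

\begin{definition}\label{def:model}
A state is a tuple $\omega=(a,b,c,r)$ with $a,b,c\ge0$ and $|r|<1$. The state process $\{\omega_i\}$ is stationary, ergodic and known to all nodes, and $\mE\log(1+a+b+c)<\infty$. At time $i$,
\begin{equation}
Y_i=\sqrt{a_i}\,X_i+\Theta_i\sqrt{c_i}\,X_{Ri}+Z_i,\qquad
Y_{Ri}=\sqrt{b_i}\,X_i+Z_{Ri}.
\end{equation}
Given the states, the pairs $(Z_i,Z_{Ri})$ are independent over time and jointly Gaussian, with zero means, unit variances and correlation $r_i$. In the \emph{synchronized} case $\Theta_i=1$, and we set $\kappa=1$. In the \emph{asynchronized} case the $\Theta_i$ are independent uniform signs known only to the destination, and we set $\kappa=0$.
\end{definition}

The message $W$ is uniform and independent of the states, signs and noises. The input $X_i$ is a function of $W$ and the states, and $X_{Ri}$ is a function of $Y_R^{i-1}$ and the states. The expected average powers are at most $P>0$ and $P_R>0$, respectively. The capacity $C$ is the supremum of the rates achievable with vanishing average error probability. The state may carry extra components that do not affect the channel, which serve for time sharing and randomization.

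\begin{remark}
A channel with $K$ parallel subchannels corresponds to a periodic state with a uniform starting point, with rates and powers divided by $K$. A complex symbol with known phases is a pair of real symbols that share a state. Our converse allows noncausal state knowledge and sequential relaying within such a group, and our schemes need neither. In \cite{LVP07} the asynchronized case is defined by requiring independent inputs. The results hold for that definition as well, because the converse uses the signs only to cancel $\Cov(X_i,X_{Ri})$.
\end{remark}

An allocation is a triple $(Q,T,Q_R)$ of nonnegative functions of the state. Here $Q$ is the source power carrying new information, $T$ is the source power used for cooperation, and $Q_R$ is the relay power. Let $\cG$ be the set of allocations with $\mE[Q+T]\le P$ and $\mE[Q_R]\le P_R$. Define $R_1=\mE[f_1]$ and $R_2=\mE[f_2]$, where
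\begin{equation}\label{eq:f}
f_1=\cC\big(a(Q+T)+cQ_R+2\kappa\sqrt{acTQ_R}\big),\qquad
f_2=\cC\big(\max\{a,b\}\,Q\big).
\end{equation}
Partial decode-and-forward, with the relay decoding in the states where $b>a$, achieves
\begin{equation}
\Clow=\sup_{\cG}\,\min\{R_1,R_2\}.
\end{equation}
See \cite[Theorems 1 and 3, Lemma 1]{LVP07} and \cite{Host05}. The scheme depends only on the two marginal channels, so it applies for every $r$. Both $f_1$ and $f_2$ are concave in $(Q,T,Q_R)$, and hence the minimax theorem gives
\begin{equation}
\Clow=\min_{0\le\alpha\le1}V(\alpha),\qquad
V(\alpha):=\sup_{\cG}\,\big[\alpha R_1+(1-\alpha)R_2\big].
\end{equation}

\begin{definition}
For a state $\omega$, let $p=(\sqrt a-r\sqrt b)^2$ and $q=(\sqrt b-r\sqrt a)^2$. Define
\begin{equation}
\tau(\omega)=\frac{\min\{p,q\}}{\max\{p,q\}},
\end{equation}
with $\tau=0$ if $a=b=0$. Let $\btau$ be the essential supremum of $\tau(\omega)$.
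\end{definition}

We will use the identity $q-p=(b-a)(1-r^2)$. The degraded subchannels have $r=\sqrt{a/b}$, and the reversely degraded ones have $r=\sqrt{b/a}$ (see \cite{Zhang10}). In both cases $\tau=0$. For independent noises, $\tau=\min\{a,b\}/\max\{a,b\}$.

The following lemma is the main tool of the converse. It is proved in Appendix \ref{app:key}.

\begin{lemma}\label{lem:key}
Let $W$ take finitely many values, and let $X$ be a function of $W$. Let $Y=\sqrt aX+Z$ and $Y_R=\sqrt bX+Z_R$, where $Z,Z_R$ are jointly Gaussian standard variables with correlation $r\in(-1,1)$, independent of $W$. Let $U\to(W,Z_R)\to Z$ be a Markov chain with $I(U;Y_R|W)<\infty$, and put
\[
\Delta=I(U;Y_R)-I(U;Y),\qquad J=I(U;Y_R|W)-I(U;Y|W).
\]
Then $J\ge0$ and
\begin{equation}\label{eq:weak}
I(X;Y)+\Delta\le I(X;Y,Y_R)+J .
\end{equation}
If $\tau<1$, then also
\begin{equation}\label{eq:key}
I(X;Y)+\Delta\le\max\{I(X;Y),I(X;Y_R)\}+\frac{J}{1-\tau}.
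\end{equation}
\end{lemma}

\begin{theorem}\label{th:up}
For every $\alpha\in[0,1]$,
\begin{equation}\label{eq:up}
C\le\sup_{\cG}\Big\{\alpha R_1+(1-\alpha)\,\mE\big[\cC(g_\alpha Q)\big]\Big\},
\qquad
g_\alpha(\omega)=
\begin{cases}
\max\{a,b\}, & \tau(\omega)\le\alpha,\\[2pt]
\dfrac{a+b-2r\sqrt{ab}}{1-r^2}, & \tau(\omega)>\alpha .
\end{cases}
\end{equation}
\end{theorem}

\begin{remark}
The cut-set bound uses the second value of $g_\alpha$ in every state. Theorem \ref{th:up} replaces it by the smaller decode-and-forward gain in all states with $\tau\le\alpha$.
\end{remark}

\begin{IEEEproof}
Fix a code of length $n$, and condition on all states and signs. Every differential entropy below is finite, because the second moments are finite and each output contains fresh Gaussian noise. Let $h_0=\frac12\log2\pi e$. Following \cite{EGN22}, we pair the past of the relay with the future $U_i=Y_{i+1}^n$ of the destination. Define
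\begin{align*}
\Delta_i&=I(U_i;Y_{Ri}|Y_R^{i-1})-I(U_i;Y_i|Y_R^{i-1}),\\
J_i&=I(U_i;Y_{Ri}|Y_R^{i-1},W)-I(U_i;Y_i|Y_R^{i-1},W).
\end{align*}
The chain rule gives
\[
h(Y_i^n|Y_R^{i-1})-h(Y_{i+1}^n|Y_R^i)=h(Y_i|Y_R^{i-1})+\Delta_i .
\]
We sum over $i$, and then repeat the computation conditioned on $W$. Since $X_{Ri}$ is a function of $Y_R^{i-1}$, we obtain
\begin{equation}\label{eq:exp}
h(Y^n)-nh_0=\sum_i\big[I(X_i;Y_i|Y_R^{i-1})+\Delta_i\big],\qquad
h(Y^n|W)-nh_0=\sum_iJ_i .
\end{equation}

Given $Y_R^{i-1}$, the relay input is a constant that can be subtracted from $Y_i$, and $(Z_i,Z_{Ri})$ is independent of $W$. Moreover, $U_i$ is a function of $W$, $Y_R^i$ and future noises. Lemma \ref{lem:key} therefore applies for almost every value of $Y_R^{i-1}$. Put
\[
Q_i=\mE\big[\Var(X_i|Y_R^{i-1})\big],\qquad
T_i=\mE\big[\mE[X_i|Y_R^{i-1}]^2\big],\qquad
Q_{Ri}=\mE[X_{Ri}^2].
\]
We claim that
\begin{equation}\label{eq:step}
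(1-\alpha)\big[I(X_i;Y_i|Y_R^{i-1})+\Delta_i\big]\le(1-\alpha)\,\cC\big(g_\alpha(\omega_i)Q_i\big)+J_i .
\end{equation}
For $\alpha=1$, this is $J_i\ge0$. For $\tau(\omega_i)\le\alpha<1$, we use \eqref{eq:key} and $(1-\alpha)/(1-\tau)\le1$. For $\tau(\omega_i)>\alpha$, we use \eqref{eq:weak}. In the last two cases, the mutual information terms are bounded by their Gaussian values and averaged by Jensen's inequality.

By \eqref{eq:exp}, $I(W;Y^n)=h(Y^n)-nh_0-\sum_iJ_i$. We bound a fraction $\alpha$ of $h(Y^n)$ by subadditivity and the remaining fraction by \eqref{eq:step}. The terms $J_i$ cancel, which leaves
\begin{equation}
I(W;Y^n)\le\sum_i\Big\{\alpha\big[h(Y_i)-h_0\big]+(1-\alpha)\,\cC\big(g_\alpha(\omega_i)Q_i\big)\Big\}.
\end{equation}
Next,
\[
h(Y_i)-h_0\le\cC\big(a_i(Q_i+T_i)+c_iQ_{Ri}+2\Theta_i\sqrt{a_ic_i}\,\Cov(X_i,X_{Ri})\big),
\]
and $|\Cov(X_i,X_{Ri})|\le\sqrt{T_iQ_{Ri}}$ because $X_{Ri}$ is a function of $Y_R^{i-1}$. The inputs do not depend on the signs. By Jensen's inequality, the average of this bound over the signs is therefore at most $f_1$ evaluated at $(Q_i,T_i,Q_{Ri})$.

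Finally, let $Q(\omega)=\frac1n\sum_i\mE[Q_i|\omega_i=\omega]$, and define $T$ and $Q_R$ in the same way. This allocation lies in $\cG$. Averaging over the states and using concavity and Fano's inequality gives \eqref{eq:up}.
\end{IEEEproof}

\begin{theorem}\label{th:cap}
If $V$ attains its minimum at some $\alpha^*\ge\btau$, then $C=\Clow$. This holds in particular if an allocation that maximizes $\btau R_1+(1-\btau)R_2$ satisfies $R_1\le R_2$.
\end{theorem}

\begin{remark}
For $\btau=0$ the condition always holds. This recovers the capacity of the Gaussian parallel channel with degraded subchannels \cite[Theorem 3]{LVP07}, apart from the subchannels with identical noises that Definition \ref{def:model} excludes. The case $\alpha^*=1$ is \cite[Theorem 5]{LVP07}. The test in Theorem \ref{th:cap} is the test of that theorem, performed at the weight $\btau$ instead of the weight $1$.
\end{remark}

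\begin{IEEEproof}
For $\alpha\ge\btau$, the right side of \eqref{eq:up} is $V(\alpha)$. Hence $C\le V(\alpha^*)=\Clow$. For the second statement, evaluate $R_1$ and $R_2$ at the given allocation. For $\alpha<\btau$,
\[
V(\alpha)\ge\alpha R_1+(1-\alpha)R_2\ge\btau R_1+(1-\btau)R_2=V(\btau),
\]
so the minimum is attained in $[\btau,1]$.
\end{IEEEproof}

\section{Resource Allocation and the Capacity Condition}\label{sec:alloc}

In this section, we first explain how $V$ is computed. We then evaluate Theorem \ref{th:cap} for a single subchannel, and finally show that its threshold cannot be lowered.

\subsection{Optimal Allocation}

The synchronized problem is nonconvex in the variables of \cite{LVP07}, but it is concave in $(Q,T,Q_R)$. Related allocations appear in \cite{Host05,Choud11,Davoodi12}. By Lagrange duality, $V(\alpha)=\min_{\lambda,\mu\ge0}D(\alpha,\lambda,\mu)$, where
\begin{equation}\label{eq:dual}
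\begin{split}
D(\alpha,\lambda,\mu)&=\mE[w(\omega)]+\lambda P+\mu P_R,\\
w(\omega)&=\sup_{Q,T,Q_R\ge0}\big[\alpha f_1+(1-\alpha)f_2-\lambda(Q+T)-\mu Q_R\big].
\end{split}
\end{equation}
Suppose that $\lambda,\mu>0$. For a given cost $\xi=\lambda T+\mu Q_R$, the largest value of $aT+cQ_R+2\kappa\sqrt{acTQ_R}$ is $\Gamma\xi$. Here $\Gamma=a/\lambda+c/\mu$ if $\kappa=1$, by the Cauchy--Schwarz inequality, and $\Gamma=\max\{a/\lambda,c/\mu\}$ if $\kappa=0$. With $g=\max\{a,b\}$, it follows that
\[
w=\max_{Q,\xi\ge0}\big[\alpha\,\cC(aQ+\Gamma\xi)+(1-\alpha)\,\cC(gQ)-\lambda Q-\xi\big].
\]
The KKT conditions give the maximizer
\begin{equation}
Q=\Big(\frac{1-\alpha}{2(\lambda-a/\Gamma)}-\frac1g\Big)^+,\qquad
\xi=\frac\alpha2-\frac{1+aQ}{\Gamma},
\end{equation}
provided that $\lambda\Gamma>a$ and this $\xi$ is positive. Otherwise $\xi=0$, and $Q$ is the positive root of $\frac{\alpha a}{1+aQ}+\frac{(1-\alpha)g}{1+gQ}=2\lambda$, or zero if there is none.

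\subsection{The Classical Gaussian Relay Channel}

We now take a constant state with $a,b,c>0$ in the synchronized case. We normalize $P=P_R=1$, so that $a$, $b$ and $c$ are the three SNRs.

\begin{corollary}\label{cor:scalar}
If $b>a$ and
\begin{equation}\label{eq:cond}
(1-r^2)^2(b-a)^3(b-c)\ge ac\,(\sqrt b-r\sqrt a)^4,
\end{equation}
then
\begin{equation}\label{eq:scalar}
C=\cC\left(\frac{\big(\sqrt{a(b-c)}+\sqrt{c(b-a)}\big)^2}{b}\right).
\end{equation}
For $r=0$, condition \eqref{eq:cond} reads $(b-a)^3(b-c)\ge ab^2c$, and it holds whenever $b\ge\frac32(a+c)$. For $r=0$ and $b<a+c$, we have $C>\Clow$.
\end{corollary}

\begin{remark}
For $r=0$, the capacity \eqref{eq:scalar} is strictly below the cut-set bound, by \cite[Theorem 2]{EGN22}. That theorem evaluates, by a Gaussian optimality argument, a bound built on the same expansion as \eqref{eq:exp}. We do not claim a smaller upper bound than theirs for a single subchannel with independent noises. The new point in this case is that the converse meets the decode-and-forward rate, which to our knowledge had not been observed.
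\end{remark}

\begin{IEEEproof}
Since $1-\tau=(b-a)(1-r^2)/q$, condition \eqref{eq:cond} says that
\begin{equation}\label{eq:cond2}
ac\le(1-\tau)^2(b-a)(b-c).
\end{equation}
Full power is optimal, so we write $Q=1-\rho^2$, $T=\rho^2$ and $Q_R=1$. Then $R_1=\cC(a+c+2\rho\sqrt{ac})$ and $R_2=\cC(b(1-\rho^2))$. These are equal at
\[
\rho^*=\frac{\sqrt{(b-a)(b-c)}-\sqrt{ac}}{b}\in[0,1),
\]
and their common value is \eqref{eq:scalar}. The function $\alpha R_1+(1-\alpha)R_2$ is concave in $\rho$. It is stationary at $\rho^*$ when $\alpha\sqrt{ac}=(1-\alpha)b\rho^*$, that is, for
\[
\alpha^*=1-\sqrt{\frac{ac}{(b-a)(b-c)}} .
\]
Hence $V(\alpha^*)=\Clow$ equals \eqref{eq:scalar}. By \eqref{eq:cond2}, $\alpha^*\ge\tau$, and Theorem \ref{th:cap} applies.

Now let $r=0$ and $b\ge\frac32(a+c)$. Put $z=1-a/b$ and $y=c/b$, so that $0<y\le z-\frac13$. We need $z^3(1-y)\ge(1-z)y$, and it suffices to check $y=z-\frac13$. There the inequality is equivalent to
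\[
z(1-z)\cdot(1+z)(4-3z)\le1 .
\]
The first factor is at most $\frac14$, and the second is at most $4$ because $z\ge\frac13$.

The last statement follows from the time-sharing argument of \cite{Mondelli18}. With independent Gaussian inputs, the destination can first decode and remove the relay signal. This creates a noiseless relay link of rate $\cC(c/(1+a))$, which exceeds $[\cC(b)-\cC(a)]^+$ when $b<a+c$. Partial decode-and-forward needs only the latter link rate to achieve $\cC(\max\{a,b\})\ge\Clow$. Compress-and-forward with a large but finite link rate approaches $\cC(a+b)$, which is strictly greater. Using it for a small fraction of the time therefore gives a rate above $\Clow$.
\end{IEEEproof}

As an example, place the relay on the unit segment between the source and the destination, at distance $d$ from the source, as in \cite{Kramer05}. Assume equal powers, independent noises and path loss exponent $2$. Then $a/b=d^2$ and $c/b=d^2/(1-d)^2$. At every SNR, decode-and-forward achieves capacity for $d\le0.45$ and does not for $d\ge0.47$.

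\subsection{Sharpness of the Threshold}

We use the following form of compress-and-forward \cite{Cover79}, \cite[Proposition 3]{Kim07}. If the relay has a separate noiseless link of rate at least $I(\hat Y;Y_R|Y)$, where $\hat Y$ is generated from $Y_R$, then the rate $I(X;Y,\hat Y)$ is achievable.

\begin{proposition}\label{prop:sharp}
For any $0<\alpha<\tau<1$, there is a channel with three subchannels such that $\btau=\tau$, the function $V$ is minimized at $\alpha$, and $C>\Clow$.
\end{proposition}

\begin{IEEEproof}
Take the equiprobable states $(A,0,0,\sqrt\tau)$, $(0,1,0,0)$ and $(0,0,1,0)$, with $A$ large. Then $\btau=\tau$. Let $Q_1=2/(1-\alpha)-1/A$, $P=(Q_1+1)/3$ and $P_R=1/3$. Give the source the powers $Q_1$ and $1$ in the first two states, and give the relay the power $1$ in the third. This allocation satisfies the KKT conditions for the weight $\alpha$, and $3R_1=3R_2=\cC(AQ_1)+\cC(1)$. Hence $\alpha$ minimizes $V$, and this common value is $3\Clow$.

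In the first state, let the relay now describe $\hat Y=Z_R+N$, where $N$ is independent Gaussian noise of large variance. The description needs a small link rate $\delta=I(\hat Y;Z_R|Y)$. It adds $I(X;\hat Y|Y)=s\delta+o(\delta)$ to the rate of that state, where
\[
s=1-\frac{\Var(Z_R|X,Y)}{\Var(Z_R|Y)}=\frac{\tau AQ_1}{1-\tau+AQ_1}.
\]
To make room on the relay link, reduce the rate in the second state by $\delta$. This frees source power $4\delta+o(\delta)$, which adds $(1-\alpha)\delta+o(\delta)$ in the first state. The three changes sum to $(s-\alpha)\delta+o(\delta)$. Since $s\to\tau$ as $A\to\infty$, this sum is positive for large $A$ and small $\delta$.
\end{IEEEproof}

\section{Fading Full-Duplex Relay Channels}\label{sec:full}

In this section, the noises are independent ($r=0$). In the notation of \cite{LVP07}, $a=\rho_1|h_1|^2$, $b=\rho_3|h_3|^2$ and $c=\rho_2|h_2|^2$. We first give a simple sufficient condition.

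\begin{corollary}
If $(1-\btau)V(0)\ge V(1)$, then $C=\Clow$. In particular, suppose that $b>0$ and that $a/b$ is bounded. Then $C=\Clow$ once $b$ is multiplied by a sufficiently large constant, in both the synchronized and asynchronized cases.
\end{corollary}

\begin{IEEEproof}
For $\alpha<\btau$, we have $V(\alpha)\ge(1-\alpha)V(0)\ge V(1)$, so Theorem \ref{th:cap} applies. As the constant grows, $\btau\to0$ and $V(0)\to\infty$, while $V(1)$ does not change.
\end{IEEEproof}

Under Rayleigh fading $\btau=1$, and Theorem \ref{th:cap} gives only the condition $\alpha^*=1$ of \cite{LVP07}. The next theorem shows that nothing more is true.

\begin{theorem}\label{th:iff}
Let $r=0$. Suppose that for all $a_0,c_0,\eta>0$, the vector $(a,b,c)$ lies with positive probability in each of the sets
\[
\mathcal E=[a_0,a_0+\eta]^2\times[0,\eta],\qquad
\mathcal F=[0,\eta]^2\times[c_0,c_0+\eta].
\]
This holds for independent Rayleigh or Rician fading. Then $C=\Clow$ if and only if $V$ attains its minimum at $\alpha=1$.
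\end{theorem}

The proof uses the following lemma on subchannels with equal source gains, which is proved in Appendix \ref{app:opp}.

\begin{lemma}\label{lem:opp}
Let $a,Q>0$, $\lambda\ge0$ and $0<\alpha<1$. There exist an integer $m$, a random vector $X$ with finite support in $\mathbb R^m$, and a finite-valued function $\hW$ of $Y_R=\sqrt aX+Z_R$ such that
\begin{equation}\label{eq:opp}
I(X;Y,\hW)-\alpha H(\hW|Y)-\lambda\,\mE\|X\|^2>m\big[\cC(aQ)-\lambda Q\big].
\end{equation}
Here $Y=\sqrt aX+Z$, and $Z,Z_R$ are independent standard Gaussian vectors, independent of $X$.
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{th:iff}]
Sufficiency follows from Theorem \ref{th:cap}. For necessity, suppose that $C=\Clow$.

A \emph{hybrid scheme} reserves some channel uses, chosen according to the state and a time-sharing variable. On these uses it sends a separate message of rate $R_0$ by compress-and-forward. On the other uses it runs partial decode-and-forward, with rate terms $R_1$ and $R_2$. We associate with it the point $(R_0+R_1,R_0+R_2,P',P_R')$, where $P'$ and $P_R'$ are the powers that it consumes. The scheme achieves the smaller of the first two coordinates.

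The set $\cS$ of these points contains the origin. It is convex, because a time-shared mixture can use one decode-and-forward code over all unreserved uses. Since $C=\Clow$, no point of $\cS$ has both rate coordinates above $\Clow$ while $P'<P$ and $P_R'<P_R$. By separation, there are $\alpha\in[0,1]$ and $\lambda,\mu\ge0$ such that
\begin{equation}\label{eq:sep}
L:=R_0+\alpha R_1+(1-\alpha)R_2-\lambda P'-\mu P_R'\le\Clow-\lambda P-\mu P_R\quad\text{on }\cS .
\end{equation}
The two rate weights can be normalized in this way because $0\in\cS$ and $P,P_R>0$.

Applying \eqref{eq:sep} to schemes with no reserved uses gives $D(\alpha,\lambda,\mu)\le\Clow$. Since $D\ge V(\alpha)\ge\Clow$, the weight $\alpha$ minimizes $V$, and \eqref{eq:sep} becomes $L\le\mE[w]$. It remains to exclude $\alpha<1$. We do so by constructing a scheme with $L>\mE[w]$.

Fix $\alpha'\in(\alpha,1)$. Since $\mE[w]$ is finite, $\lambda>0$, and $\mu>0$ unless $\alpha=0$. The supremum in \eqref{eq:dual} can thus be restricted to bounded powers, so $w$ is continuous in $(a,b,c)$. Choose $a_0>2\lambda$ and $Q_0=1/(2\lambda)-1/a_0$. Then
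\[
w(a_0,a_0,0)=\cC(a_0Q_0)-\lambda Q_0 .
\]
Since $\cC(cy)\le\cC(c)+\cC(y)$, we have $w(0,0,c)\le\alpha\,\cC(c)+O(1)$ as $c\to\infty$. Hence we can choose $c_0$ with $w(0,0,c_0)+\mu<\alpha'\cC(c_0)$.

Apply Lemma \ref{lem:opp} to $(a_0,Q_0,\lambda,\alpha')$, and set
\[
I_0=\tfrac1mI(X;Y,\hW),\qquad H_0=\tfrac1mH(\hW|Y),\qquad P_0=\tfrac1m\mE\|X\|^2 .
\]
For small $\eta$, the sets $\mathcal E$ and $\mathcal F$ are disjoint, and
\begin{equation}\label{eq:box}
\sup_{\mathcal E}w<I_0-\alpha'H_0-\lambda P_0,\qquad
\sup_{\mathcal F}w+\mu\le\alpha'\cC(c_0).
\end{equation}

Reserve a small fraction $\epsilon$ of all uses, with states in $\mathcal E$. On these the relay is silent, and both receivers add noise to reduce their gains to $a_0$. Reserve a further fraction $\epsilon H_0/\cC(c_0)$, with states in $\mathcal F$. On these the source is silent and the relay sends with power $1$, which provides a link of rate $\epsilon H_0$. Compress-and-forward over super-symbols of length $m$, with $\hat Y=\hW$, then achieves $R_0=\epsilon I_0$. On all other uses, take the allocation that attains $w$. By \eqref{eq:box},
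\[
L-\mE[w]\ge\epsilon\Big(I_0-\lambda P_0-\sup_{\mathcal E}w\Big)-\frac{\epsilon H_0}{\cC(c_0)}\Big(\sup_{\mathcal F}w+\mu\Big)>0,
\]
which is the required contradiction.
\end{IEEEproof}

\begin{remark}
In the synchronized case with Rayleigh fading, $\alpha=1$ never minimizes $V$ (compare \cite[Sec.~III-B]{LVP07}), and hence $C>\Clow$ for all powers. To see this, choose $\lambda,\mu$ with $D(1,\lambda,\mu)=V(1)$. Both are positive, and $\lambda\Gamma>a$ almost surely, so the maximizer in $w$ has $Q=0$. The left derivative of $D$ at $\alpha=1$ is then $\mE[f_1-f_2]=\mE[f_1]>0$. Thus $V(\alpha)\le D(\alpha,\lambda,\mu)<V(1)$ for $\alpha$ slightly below $1$.
\end{remark}

\section{Fading Half-Duplex Relay Channels}\label{sec:half}

In this section, the source transmits during a fraction $\theta$ of the channel resource and the relay transmits during the rest. In Scenarios I, II and III of \cite{LVP07}, the fraction $\theta$ is respectively $\frac12$, an optimized constant, and an optimized function of the state. For each scenario, let the suprema that define $\Clow$ and $V$ also range over the permitted $\theta$. We still have $\Clow=\min_\alpha V(\alpha)$, because the rate terms are jointly concave in $\theta$ and the powers \cite[Lemmas 2 and 3]{LVP07}.

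\begin{corollary}
In each of the three scenarios, $C=\Clow$ if $V$ attains its minimum at some $\alpha^*\ge\btau$. Under Rayleigh fading with a fixed $\theta\in(0,1)$, $C=\Clow$ if and only if $V$ attains its minimum at $\alpha=1$.
\end{corollary}

\begin{IEEEproof}
For a given $\theta$, the channel is an instance of Definition \ref{def:model}. Its state is $(a,b,0,0)$ with probability $\theta$ and $(0,0,c,0)$ otherwise, and the latter states have $\tau=0$. By Theorem \ref{th:up}, the capacity for every permitted $\theta$ is at most $V(\alpha^*)=\Clow$. For fixed $\theta$ and Rayleigh fading, this state satisfies the hypothesis of Theorem \ref{th:iff}.
\end{IEEEproof}

The first statement extends \cite[Theorems 6 and 7]{LVP07}, which require $\alpha^*=1$.

Lemma \ref{lem:opp} also has a consequence for the channel studied in \cite{Wu19}. That channel has constant gains $a=b>0$, independent noises, source power $P$, and a noiseless relay link of rate $C_0$. Denote its capacity by $C(C_0)$.

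\begin{corollary}
The capacity satisfies $C(C_0)=\cC(aP)+C_0-o(C_0)$ as $C_0\to0$.
\end{corollary}

\begin{remark}
Compress-and-forward with Gaussian input and quantization has slope $aP/(1+2aP)<\frac12$ at $C_0=0$. It is therefore strictly suboptimal for small $C_0$ at every SNR.
\end{remark}

\begin{IEEEproof}
The cut-set bound gives $C(C_0)\le\cC(aP)+C_0$. For the lower bound, fix $\alpha\in(0,1)$ and apply Lemma \ref{lem:opp} with $Q=P$ and $\lambda=a/(2(1+aP))$. Define $I_0,H_0,P_0$ as before. Since $P$ maximizes $\cC(ay)-\lambda y$ over $y\ge0$, inequality \eqref{eq:opp} forces $H_0>0$.

Use this code for a fraction $\epsilon=C_0/H_0$ of the time, and use direct transmission with the remaining power otherwise. The resulting rate is
\[
\cC(aP)+\epsilon\big[I_0-\cC(aP)-\lambda(P_0-P)\big]+O(\epsilon^2).
\]
By \eqref{eq:opp}, this exceeds $\cC(aP)+\alpha C_0$ for small $C_0$. Letting $\alpha\to1$ completes the proof.
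\end{IEEEproof}

\section{Concluding Remarks}\label{sec:concl}

We have shown that partial decode-and-forward achieves the capacity of a parallel or fading Gaussian relay channel whenever $\alpha^*\ge\btau$. No smaller function of $\btau$ can serve as the threshold, and under Rayleigh fading the condition is also necessary.

We have not shown that the condition is necessary for each individual channel. The examples in Proposition \ref{prop:sharp} use correlated noises, and a lower threshold may hold for independent noises when $0<\btau<1$. For the classical Gaussian relay channel, the optimality of decode-and-forward remains undecided when $b\ge a+c$ and \eqref{eq:cond} fails. For independent noises, this range is contained in $a+c\le b<\frac32(a+c)$. We also do not determine the capacity in the cases where decode-and-forward is suboptimal.

\appendices

\section{Proof of Lemma \ref{lem:key}}\label{app:key}

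The Markov chain gives $J=I(U;Y_R|W,Y)\ge0$. Moreover,
\[
\Delta\le I(U;Y_R|Y)\le I(U,W;Y_R|Y)=I(X;Y_R|Y)+J,
\]
which is \eqref{eq:weak}. This also proves \eqref{eq:key} when $a=b=0$. In all other cases, $\tau<1$ means $a\ne b$.

We may assume that $U$ takes finitely many values. Indeed, quantizing $U$ preserves the Markov chain, and the four mutual informations in $\Delta$ and $J$ converge as the quantization is refined.

We interpolate between $Y$ and $Y_R$ by exchanging the first observation for the second in infinitesimal steps. This is a continuous analogue of the expansion \eqref{eq:exp}. The derivative formula below is a variant of de Bruijn's identity and of the relation between mutual information and estimation error \cite{Guo05}.

\emph{Step 1: Interpolation.} Let $B_t$ and $B_t^R$ be standard Brownian motions with correlation $r$, independent of $W$. Take $Z=B_1$ and $Z_R=B_1^R$, and generate $U$ from $(W,Z_R)$ alone. Define
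\[
O_t=\big(t\sqrt b\,X+N_1,\ (1-t)\sqrt a\,X+N_2\big),\qquad N_1=B_t^R,\quad N_2=B_1-B_t .
\]
Then $O_0=(0,Y)$ and $O_1=(Y_R,0)$. For $0<t<1$, the variables $N_1$ and $N_2$ are independent. Let $\gamma_t$ be their joint density, and put
\[
v=(1-t)(1-r^2),\qquad \zeta=(Z_R-N_1-rN_2)/v .
\]
The variable $v\zeta$ is Gaussian with variance $v$ and is independent of $(W,O_t)$.

Let $\phi_v$ be the centered Gaussian density with variance $v$. Given $X=x$, the density of $(O_t,Z_R)$ at $(o,z)$ is $\gamma_t(o)\,\ell$, where
\[
\ell=\exp\Big(\sqrt b\,xo_1+\sqrt a\,xo_2-\frac{tb+(1-t)a}{2}x^2\Big)\,
\phi_v\Big(z-o_1-ro_2+\big(t\sqrt b+r(1-t)\sqrt a\big)x\Big).
\]
Write $\partial_j=\partial/\partial o_j$ and $\mathcal A=\frac12(\partial_1^2-\partial_2^2)$. Direct differentiation gives
\begin{equation}\label{eq:pde}
\partial_1\log\ell=\sqrt b\,x+\zeta,\qquad
\partial_2\log\ell=\sqrt a\,x+r\zeta,\qquad
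\partial_t\ell=-\mathcal A\ell,\qquad
\partial_t\gamma_t=\mathcal A\gamma_t .
\end{equation}

\emph{Step 2: Derivatives.} Let $S$ be one of $\emptyset$, $U$, $W$ and $(U,W)$. Given $S=s$, the density of $O_t$ is $\gamma_tL_s$, where $L_s$ is the average of $\ell$ over $W$, integrated over $z$, with weight $\Pr(S=s|W,Z_R=z)/\Pr(S=s)$. This weight does not depend on $t$, so $\partial_tL_s=-\mathcal AL_s$.

Let $D_S(t)=\mE[\log L_S(O_t)]$. Integration by parts gives
\[
\frac{d}{dt}\int\gamma_tL_s\log L_s=\int\gamma_t\,(\partial_t+\mathcal A)(L_s\log L_s)
=\frac12\int\gamma_t\,\frac{(\partial_1L_s)^2-(\partial_2L_s)^2}{L_s}.
\]
To justify this, note that $L_s$ is a finite sum of terms, each an exponential of a linear function times a Gaussian smoothing of a bounded nonnegative function. On compact subintervals of $(0,1)$, the function $L_s$, its derivatives and $\|\nabla L_s\|^2/L_s$ grow at most exponentially in $\|o\|$. Also $|\log L_s|$ grows at most quadratically, whereas $\gamma_t$ has Gaussian decay. By \eqref{eq:pde} and Bayes' rule, we obtain
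\begin{equation}\label{eq:deb}
2D_S'(t)=\mE\Big[\mE[\sqrt b\,X+\zeta\,|\,O_t,S]^2-\mE[\sqrt a\,X+r\zeta\,|\,O_t,S]^2\Big].
\end{equation}

Define
\begin{gather*}
G=I(U;O_t)=D_U-D_\emptyset,\qquad
F=I(U;O_t|W)=D_{(U,W)}-D_W,\\
K=I(X;O_t)=D_W-D_\emptyset,
\end{gather*}
and
\begin{align*}
x_1&=\mE[X|O_t,U]-\mE[X|O_t], & x_2&=X-\mE[X|O_t,U],\\
u_1&=\mE[\zeta|O_t,U], & u_2&=\mE[\zeta|O_t,U,W]-u_1 .
\end{align*}
The variables $x_1$ and $u_1$ are orthogonal to $x_2$ and $u_2$, and all four are orthogonal to functions of $O_t$. Since $\mE[\zeta|O_t,W]=0$, the sum $u_1+u_2$ is orthogonal to functions of $(O_t,W)$. In particular it is orthogonal to $x_1+x_2$, so that
\begin{equation}\label{eq:orth}
\mE[x_1u_1]=-\mE[x_2u_2].
\end{equation}
With $k=\sqrt b-r\sqrt a$, so that $k^2=q$, formula \eqref{eq:deb} yields
\begin{align*}
2G'&=(b-a)\,\mE x_1^2+2k\,\mE[x_1u_1]+(1-r^2)\,\mE u_1^2,\\
2F'&=(1-r^2)\,(\mE u_1^2+\mE u_2^2),\\
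2K'&=(b-a)\,(\mE x_1^2+\mE x_2^2).
\end{align*}

\emph{Step 3: Completing the square.} If $b<a$, then $q/(a-b)=(1-r^2)\tau/(1-\tau)$. Hence
\[
2G'\le\Big(\frac q{a-b}+1-r^2\Big)\mE u_1^2\le\frac{2F'}{1-\tau}.
\]
If $b>a$, then $q/(b-a)=(1-r^2)/(1-\tau)$. Hence, by \eqref{eq:orth},
\begin{align*}
2G'-2K'&=-(b-a)\,\mE x_2^2-2k\,\mE[x_2u_2]+(1-r^2)\,\mE u_1^2\\
&\le\frac q{b-a}\,\mE u_2^2+(1-r^2)\,\mE u_1^2\le\frac{2F'}{1-\tau}.
\end{align*}

\emph{Step 4: End points.} We integrate over $[\epsilon,1-\epsilon]$ and let $\epsilon\to0$. The function $K(t)$ is the mutual information across a Gaussian channel with gain $tb+(1-t)a$. It is continuous and monotone, with end values $I(X;Y)$ and $I(X;Y_R)$.

The functions $L_s$ are jointly continuous in $(t,o)$ at $t=0$, and $O_t\to O_0$ almost surely. The posterior laws of $U$ therefore converge, which gives $G(\epsilon)\to I(U;Y)$ and $F(\epsilon)\to I(U;Y|W)$.

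At the other end, $F(t)\le I(U;Y_R|W)$ by data processing, and $\liminf G(1-\epsilon)\ge I(U;Y_R)$ by lower semicontinuity. We conclude that
\[
\Delta\le\big[I(X;Y_R)-I(X;Y)\big]^++\frac J{1-\tau},
\]
which is \eqref{eq:key}. \hfill$\blacksquare$

\section{Proof of Lemma \ref{lem:opp}}\label{app:opp}

We use a code whose rate is slightly above the capacity of either link. The relay decodes when its noise is favorable and declares an erasure otherwise. Its output then supplies information of order $\sqrt m$, while its entropy given the codeword stays bounded. The tools are threshold decoding and the normal approximation, as in \cite{PPV10}.

Put $S=aQ$ and $\sigma^2=S/(1+S)$. Fix $t>0$ with $t^2>1+2/(1-\alpha)$, and let
\[
M=\big\lceil\exp\big(m\,\cC(S)+t\sigma\sqrt m\big)\big\rceil .
\]
Draw codewords $X_1,\ldots,X_M$ independently from $\mathcal N(0,QI_m)$, and let $X=X_W$ with $W$ uniform. Let $\imath(x;y)$ be the logarithm of the ratio of the $\mathcal N(\sqrt a\,x,I_m)$ density to the $\mathcal N(0,(1+S)I_m)$ density at $y$. The relay sets $\hW$ equal to the least $j$ with $\imath(X_j;Y_R)>\log(Mm)$, and sets $\hW=0$ if there is none.

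For each codebook, $H(\hW|Y)\le H(W|Y)-H(W|Y,\hW)+H(\hW|W)$. Therefore
\begin{equation}\label{eq:obj}
I(X;Y,\hW)-\alpha H(\hW|Y)\ge\log M-\alpha H(W|Y)-(1-\alpha)H(W|Y,\hW)-\alpha H(\hW|W).
\end{equation}
From now on, entropies are conditioned on the codebook and averaged over it.

Let $\mathcal A$ be the event that the transmitted codeword fails the threshold test. Let $\mathcal B$ be the event that some other codeword passes it. For $j\ne W$, the variable $e^{\imath(X_j;y)}$ has mean $1$ for every $y$, so Markov's inequality gives $\Pr(\mathcal B)\le1/m$. Outside $\mathcal B$, we have $\hW=0$ on $\mathcal A$ and $\hW=W$ off $\mathcal A$. Conditioning on the indicators of the two events gives
\begin{align*}
H(\hW|W)&\le2\log2+\Pr(\mathcal B)\log(M+1)=O(1),\\
H(W|Y,\hW)&\le2\log2+\Pr(\mathcal B)\log M+\mE\big[-1_{\mathcal A}\log\Pr(W|Y)\big].
\end{align*}
In the second line, we bounded the entropy on $\mathcal A\setminus\mathcal B$ by the cross entropy with the posterior $\Pr(\cdot|Y)$.

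Given $(W,X,Y,Y_R)$, Jensen's inequality over the other codewords bounds the mean of $-\log\Pr(W|Y)$ by
\[
\log\big(1+Me^{-\imath(X;Y)}\big)\le\Lambda+\log2,\qquad
\Lambda:=\big(\log M-\imath(X;Y)\big)^+ .
\]
Thus $H(W|Y)\le\mE[\Lambda]+O(1)$ and $H(W|Y,\hW)\le\mE[\Lambda1_{\mathcal A}]+O(1)$.

The variable $\imath(X;Y)-m\,\cC(S)$ is a sum of $m$ independent copies of
\[
\frac{S(\tilde X^2-1)+2\sqrt S\,\tilde XZ-S(Z^2-1)}{2(1+S)},
\]
where $\tilde X$ and $Z$ are independent standard Gaussian variables. The same holds for $\imath(X;Y_R)$, with the same $\tilde X$ and with $Z_R$ in place of $Z$. Each summand has variance $\sigma^2$, and the two summands have correlation $\varrho=S/(2(1+S))<\frac12$.

Let $(N,N_R)$ be a standard Gaussian pair with correlation $\varrho$. The central limit theorem applies, and the normalized sums are uniformly integrable because they have unit variance. Hence the average of the right side of \eqref{eq:obj} is at least $m\,\cC(S)+\sigma\sqrt m\,(\Psi+o(1))$, where
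\[
\Psi=-\mE(N-t)^++(1-\alpha)\,\mE\big[(t-N)^+1\{N_R>t\}\big].
\]

Let $\phi$ and $\bar\Phi$ be the standard Gaussian density and tail function. Then
\[
\mE(N-t)^+=\phi(t)-t\bar\Phi(t),\qquad
\mE\big[(t-N)^+1\{N_R>t\}\big]\ge t\bar\Phi(t)-\varrho\,\phi(t).
\]
The standard bound $\bar\Phi(t)\ge t\phi(t)/(1+t^2)$ now gives
\[
\Psi\ge\frac{\phi(t)}{1+t^2}\Big[\frac{(1-\alpha)(t^2-1)}2-1\Big]>0 .
\]
The codebook average of $\mE\|X\|^2$ is $mQ$. For large $m$, inequality \eqref{eq:opp} therefore holds on average, and so it holds for some codebook. \hfill$\blacksquare$

\end{document}
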